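\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,hyperref,cleveref}
\usepackage{fullpage}
\usepackage{framed}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Paren}[1]{\left(#1\right)}

\title{An $n/2^{\Omega(\sqrt{\log n})}$-Approximation Algorithm \\for Maximum Balanced Biclique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Maximum Balanced Biclique (MBB) problem asks for a largest $K_{k,k}$ in a bipartite graph whose two sides have $n$ vertices each. For every constant $\eps > 0$, we give a randomized polynomial-time algorithm with approximation ratio $O\big(n/2^{(2-\eps)\sqrt{\log_2 n}}\big)$, improving on the ratio $O\big(n(\log\log n/\log n)^3\big)$ of Manurangsi~\cite{Man26}. We obtain the same ratio for Maximum Clique. There, it improves on Feige's polynomial-time algorithm~\cite{Feige04} and on Lovett's recent quasi-polynomial-time $n/2^{\Omega((\log n)^{1/3})}$-approximation~\cite{Lovett26}. We also show that the exponent $\sqrt{\log n}$ is optimal for the sum-of-squares relaxations of MBB, up to an $O(\sqrt{\log\log n})$ factor.
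\end{abstract}

\section{Introduction}

For the \emph{Maximum Clique} problem on $n$-vertex graphs, a single vertex is an $n$-approximation, and it is NP-hard to achieve ratio $n^{1-\eps}$ for any constant $\eps>0$~\cite{Hastad99,Zuckerman07}. The question is therefore how much can be saved over the trivial ratio. Khot and Ponnuswami~\cite{KP06} showed that a factor of $2^{(\log n)^{3/4+\eps}}$ cannot be saved unless NP has randomized quasi-polynomial-time algorithms. Published polynomial-time algorithms save only polylogarithmic factors: Boppana and Halld\'orsson~\cite{BH92} achieve ratio $O(n/(\log n)^2)$, and Feige~\cite{Feige04} achieves $O(n(\log\log n)^2/(\log n)^3)$. Very recently, Lovett~\cite{Lovett26} used ideas from additive combinatorics to reach $n/2^{\Omega((\log n)^{1/3})}$ in time $n^{O((\log n)^{1/3})}$.

This paper concerns the bipartite counterpart, \emph{Maximum Balanced Biclique (MBB)}. The input is a bipartite graph $G=(U,V,E)$ with $|U|=|V|=n$. A \emph{$k$-biclique}, or balanced biclique of size $k$, is a copy of $K_{k,k}$ in $G$, and we wish to find one with $k$ as large as possible. Ratio $n^{1-\eps}$ is again hard to achieve, assuming the Small Set Expansion Hypothesis or a strong form of the Unique Games Conjecture~\cite{BGHKK17,Man18}.

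On the algorithmic side, Chalermsook, Jiamjitrak and Orgo~\cite{CJO20} gave an $O(n/(\log n)^2)$-approximation for MBB. Manurangsi~\cite{Man26} improved this to $O(n(\log\log n/\log n)^3)$ by rounding a semidefinite program (SDP). Lovett does not treat MBB, but his result has consequences for it. The matching technique of~\cite{CJO20} transfers his guarantee to MBB, and running his algorithm on blocks of $2^{(\log n)^{3/4}}$ vertices gives ratio $n/2^{\Omega((\log n)^{1/4})}$ in polynomial time. To our knowledge, these are the best bounds that follow directly from earlier work.

\subsection{Our Contribution}

We raise the power of $\log n$ in the exponent to $1/2$, in polynomial time. (All logarithms are in base two.)

\begin{theorem}[Main Theorem] \label{thm:main}
For every constant $\eps>0$, Maximum Balanced Biclique has a randomized polynomial-time algorithm with approximation ratio $O\Paren{n/2^{(2-\eps)\sqrt{\log n}}}$. The same holds for Maximum Clique and for Chromatic Number.
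\end{theorem}

For Chromatic Number, this should be compared with Halld\'orsson's ratio $O(n(\log\log n)^2/(\log n)^3)$~\cite{Hal93}. Without randomness, we obtain the ratio of \Cref{thm:main} for MBB and Maximum Clique in time $n^{O(\sqrt{\log n})}$, and ratio $n/2^{\Omega((\log n)^{1/3})}$ in polynomial time. We also note that Feige and Kogan~\cite{FK04} derived hardness for MBB from the assumption that approximating Maximum Clique within $n/2^{c\sqrt{\log n}}$ is NP-hard for a small $c>0$. By \Cref{thm:main}, this assumption fails for every $c<2$ unless NP $\subseteq$ BPP.

We do not prove a matching NP-hardness result, but we give two kinds of evidence that $\sqrt{\log n}$ is the right exponent. The first is an unconditional statement about the sum-of-squares (SoS) hierarchy. Its second part adapts Tulsiani's integrality gap for independent sets~\cite{Tul09}.

\begin{theorem}[SoS Integrality Gap] \label{thm:sos}
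The SoS relaxations of MBB satisfy the following.
\begin{enumerate}
\item[(a)] At some degree $O(\sqrt{\log n})$, the integrality gap is at most $n/2^{\Omega(\sqrt{\log n})}$.
\item[(b)] For infinitely many $n$, the integrality gap is at least $n/2^{O(\sqrt{\log n\log\log n})}$ at degree $2^{\Omega(\sqrt{\log n\log\log n})}$.
\end{enumerate}
\end{theorem}

The second concerns arbitrary algorithms. If the constant $2$ in \Cref{thm:main} could be made arbitrarily large, then in quasi-polynomial time we could find an $n^{1-\eps}$-biclique whenever an $(n/3)$-biclique exists. The same improvement for Maximum Clique would let us color $3$-colorable graphs with $O(n^\eps)$ colors, for every $\eps>0$ (\Cref{prop:product}).

\paragraph{Proof Overview.}
Write the optimum as $n/t$. If $t\ge 2^{2\sqrt{\log n}}$, a single edge is good enough. \Cref{thm:main} thus reduces to the next statement, whose running time is polynomial for all $t\le 2^{O(\sqrt{\log n})}$.

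\begin{theorem}[Main Rounding] \label{thm:rounding}
Fix a constant $\delta\in(0,1)$. Given an integer $t\ge2$ and a bipartite graph that has a balanced biclique of size at least $n/t$, we can find a balanced biclique of size at least
\[ \frac{1}{256}\cdot n^{\frac{1-\delta}{\log(2t)}} \]
with high probability in time $t^{O(\log t)}\cdot\poly(n)$, or deterministically in time $n^{O(\log t)}$. The same holds for cliques in $n$-vertex graphs.
\end{theorem}

In comparison, Gaussian rounding finds bicliques~\cite{Man26} and cliques~\cite{AK98} of size $n^{\Omega(1/t)}$. The closest earlier result, stated here for cliques, is the following.

\begin{theorem}[\cite{Lovett26}] \label{thm:lovett}
There is a constant $c>0$ such that, if $2\le t\le 2^{c(\log n)^{1/3}}$ is a power of two and an $n$-vertex graph has a clique of size at least $n/t$, then a clique of size $t$ can be found deterministically in time $n^{O(\log t)}$.
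\end{theorem}

We do not use \Cref{thm:lovett}, but our proof shares its starting point. Lovett takes an SoS pseudo-distribution over cliques. Non-adjacent vertices are negatively correlated, while entrywise powers of the covariance matrix are positive semidefinite. Hence, if non-edges have density more than about $2^{-p}$, then a $t^{-O(p)}$ fraction of the pairs have strong \emph{positive} correlation. This use of high moments comes from the work of Kelley and Meka~\cite{KM23} (see also~\cite{BS23,JMTZ25}). Conditioning on one vertex then raises the marginals of a $t^{-O(p)}$ fraction of the vertices by a constant factor. After $O(\log t)$ rounds, one reaches a set with few non-edges.

This approach has two costs. It loses a factor $t^{O(p)}$ in the number of vertices in every round, and it needs $\Theta(\log t)$ levels of SoS. To remove the first cost, we never threshold the marginals, and measure progress by their $\ell_p$ norm instead. The loss is then $t^p$ over all rounds together, which allows $p\approx\log n/\log t$. To remove the second, we replace conditioning by a sequence of convex programs of polynomial size.

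\paragraph{Our Convex Relaxation.}
We treat bicliques and cliques together. Let $H$ be a graph on a vertex set $W=W_1\cup W_2$ with $|W_1|=|W_2|=n$. For MBB, we take $W_1=U$ and $W_2=V$, and obtain $H$ from $G$ by adding all edges inside $U$ and inside $V$. For Maximum Clique, $H$ is the input graph and $W_1=W_2=W$. In both cases, $H$ has a clique $K$ such that $K_s:=K\cap W_s$ has size at least $n/t$ for $s=1,2$. A \emph{non-edge} is an ordered pair of distinct non-adjacent vertices of $H$.

The relaxation appears in \Cref{fig:relaxation}. Its variables are a vector $x\in\R^W$ and a symmetric matrix $X\in\R^{W\times W}$. Its parameters are an integer $p\ge2$ and, for $s=1,2$, a probability distribution $\mu_s$ on $W_s$ and a number $a_s\ge1$.

\begin{figure}[htbp]
\begin{framed}
\begin{align}
\text{Minimize}\qquad & \Psi(X):=\sum_{s=1}^2 \frac{1}{a_s^{2p}}\sum_{u,v\in W_s}X_{uv}^p \nonumber\\
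\text{Subject to}\qquad & X-xx^\top\succeq0 \label{eq:psd}\\
& X_{uu}=x_u,\quad X_{uv}\ge0 &&\forall u,v\in W \label{eq:diag}\\
& X_{uv}=0 &&\forall\text{ non-edges }(u,v) \label{eq:nonedge}\\
& \sum_{v\in W_s}\mu_s(v)^{1-1/p}\,x_v\ge a_s &&\forall s\in\{1,2\} \label{eq:guess}
\end{align}
\end{framed}
\caption{Convex Relaxation for MBB and Maximum Clique} \label{fig:relaxation}
\end{figure}

Constraints \eqref{eq:psd}--\eqref{eq:nonedge} form the usual SDP for cliques. Constraint \eqref{eq:guess} is a guess about where $K$ lies. Suppose that the guess is right, so that the indicator vector of $K$ gives a feasible solution. If the optimum is small, then the weights $x_v^p$ put little mass on non-edges, and we can extract a large solution. If the optimum is large, we use the fact that moving from the optimal point towards $K$ cannot decrease $\Psi$. This says that the gradient of $\Psi$ has a large sum over $K\times K$. We show that either the row norms or a random row of the gradient then give a right guess in which some $a_s$ has grown by a constant factor, with probability $t^{-O(1)}$. This growth can happen only $O(\log t)$ times, so the whole procedure succeeds with probability $t^{-O(\log t)}$. \Cref{sec:rounding} contains the details.

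\section{Preliminaries}

Let $\cT$ be the set of pairs $(x,X)$ that satisfy \eqref{eq:psd}--\eqref{eq:nonedge}. It is convex, since \eqref{eq:psd} is equivalent to $\left(\begin{smallmatrix}1&x^\top\\x&X\end{smallmatrix}\right)\succeq0$. All entries of its points lie in $[0,1]$, and it contains $(\one_K,\one_K\one_K^\top)$ for every clique $K$. We write
\[
f_s(x)=\sum_{v\in W_s}x_v^p,\qquad F_s(X)=\sum_{u,v\in W_s}X_{uv}^p,\qquad Q(x)=\sum_{\text{non-edges }(u,v)\in W_1\times W_2}x_u^p\,x_v^p.
\]
For a distribution $\mu$ on $W_s$ and a set $R\subseteq W_s$, H\"older's inequality gives
\begin{equation} \label{eq:holder}
\sum_{v\in W_s}\mu(v)^{1-1/p}\,x_v\le f_s(x)^{1/p}
\qquad\text{and}\qquad
\sum_{v\in R}\mu(v)^{1-1/p}\le n^{1/p}\,\mu(R)^{1-1/p}.
\end{equation}

\subsection{A Moment Inequality}

The first lemma is a weighted, two-sided form of the positivity argument in~\cite{KM23,Lovett26}.

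\begin{lemma} \label{lem:moment}
Every $(x,X)\in\cT$ satisfies $2^{p-1}\,Q(x)\le\sqrt{F_1(X)F_2(X)}$.
\end{lemma}

\begin{proof}
By \eqref{eq:psd}, there are vectors $c_u$ with $X_{uv}=x_ux_v+\langle c_u,c_v\rangle$. For $0\le j\le p$, let $T_{s,j}=\sum_{u\in W_s}x_u^{p-j}\,c_u^{\otimes j}$, where zeroth powers equal $1$. Then
\begin{equation} \label{eq:tensor}
\langle T_{s,j},T_{s',j}\rangle=\sum_{u\in W_s}\sum_{v\in W_{s'}}(x_ux_v)^{p-j}\langle c_u,c_v\rangle^j .
\end{equation}
By the binomial theorem, $F_s(X)=\sum_{j=0}^p\binom pj\|T_{s,j}\|^2$. When $j$ is even, every term of \eqref{eq:tensor} is non-negative. Moreover, a non-edge has $\langle c_u,c_v\rangle=-x_ux_v$ and so contributes exactly $x_u^px_v^p$. Hence $Q(x)\le\langle T_{1,j},T_{2,j}\rangle$ for every even $j$. By Cauchy--Schwarz,
\[
2^{p-1}Q(x)=\sum_{j\text{ even}}\binom pj Q(x)\le\sum_{j\text{ even}}\binom pj\|T_{1,j}\|\,\|T_{2,j}\|\le\sqrt{F_1(X)F_2(X)}. \qedhere
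\]
\end{proof}

\subsection{Biclique and Clique Extraction}

Next, we turn weights with little mass on non-edges into an integral solution. The first case below is a weighted form of the greedy extraction in~\cite{Man26}, and the second is the argument of Motzkin and Straus~\cite{MS65}.

\begin{lemma}[Extraction] \label{lem:extraction}
Suppose that $x\in[0,1]^W$ and an integer $r\ge1$ satisfy
\begin{equation} \label{eq:extract}
f_1(x),\,f_2(x)\ge2r\qquad\text{and}\qquad Q(x)\le\frac{f_1(x)f_2(x)}{4r}.
\end{equation}
Then we can find, in polynomial time, an $r$-biclique of $G$ in the MBB case, and a clique of size at least $r$ in the Maximum Clique case.
\end{lemma}

\begin{proof}
Let $\pi_s$ be the distribution on $W_s$ given by $\pi_s(v)=x_v^p/f_s(x)$. Each vertex has probability at most $\frac1{2r}$, and a pair drawn from $\pi_1\times\pi_2$ is a non-edge with probability at most $\frac1{4r}$.
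\begin{itemize}
\item \textbf{Bicliques:} Call $u\in U$ \emph{light} if its non-neighbors in $V$ have $\pi_2$-mass at most $\frac1{2r}$. By Markov's inequality, the light vertices have $\pi_1$-mass at least $\frac12$, so there are at least $r$ of them. Take any $r$. Their common neighborhood has $\pi_2$-mass at least $\frac12$, so it also has at least $r$ vertices.
\item \textbf{Cliques:} Here $\pi_1=\pi_2=:\pi$. Let $A$ be the $0/1$ matrix with ones on the diagonal and on the non-edges. Then $\pi^\top A\pi\le\frac1{2r}+\frac1{4r}<\frac1r$. If the support of $\pi$ contains a non-edge $(u,v)$, this quadratic form is affine in the direction $\one_{\{u\}}-\one_{\{v\}}$. We can thus move all the mass from one of $u,v$ to the other without increasing it. After fewer than $n$ such steps, the support is a clique $C$, and $\frac1{|C|}\le\sum_v\pi(v)^2=\pi^\top A\pi<\frac1r$. \qedhere
\end{itemize}
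\end{proof}

\subsection{Solving the Relaxation}

We need two consequences of optimality, and both survive when the relaxation is solved only approximately. In the next lemma, we assume that $p\le\log n$ and that the numbers $a_s$ and $\mu_s(v)$ can be computed to $b$ bits in time $\poly(n,b)$.

\begin{lemma} \label{lem:solve}
In time $\poly(n)$, we can compute a point $(x,X)\in\cT$ with $O(\log n)$-bit rational entries that has the following property. For every clique $K$ such that $\one_K$ satisfies \eqref{eq:guess},
\begin{align}
f_s(x)&\ge a_s^p/2\qquad\text{for }s=1,2, \label{eq:mass}\\
\sum_{s=1}^2\frac1{a_s^{2p}}\sum_{u,v\in K_s}X_{uv}^{p-1}&\ge\Psi(X)-\frac1p. \label{eq:first-order}
\end{align}
\end{lemma}

\begin{proof}
We replace \eqref{eq:guess} by the convex penalty
\[ \Pi(x)=6pn^2\sum_{s=1}^2\max\Big\{0,\ 1-\frac1{a_s}\sum_{v\in W_s}\mu_s(v)^{1-1/p}x_v\Big\}, \]
and compute $(x,X)\in\cT$ that minimizes $\Psi+\Pi$ over $\cT$ up to additive error $\eta=\frac1{4p^2n^2}$.

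To see that this takes polynomial time, view $\cT$ as a body in the free coordinates $x_u$ (for vertices) and $X_{uv}$ (for edges of $H$). By diagonal dominance, it contains a ball of radius $1/\poly(n)$ around the point with $x_u=\frac1{4|W|}$ and $X_{uv}=\frac1{16|W|^2}$. The objective is convex and $\poly(n)$-Lipschitz on $\cT$, and writing $|X_{uv}|^p$ for $X_{uv}^p$ extends it convexly to the whole space. The ellipsoid method~\cite[Section 4.3]{GLS88} therefore returns a nearly feasible, nearly optimal point, to any inverse polynomial accuracy. Moving this point slightly towards the center of the ball and rounding it gives a point of $\cT$ with $O(\log n)$-bit entries.

Now let $K$ be as in the statement and let $Y=\one_K\one_K^\top$. Since $\Pi(\one_K)=0$, we have $\Pi(x)\le\Psi(Y)+\eta\le3n^2$. Thus $\sum_{v\in W_s}\mu_s(v)^{1-1/p}x_v\ge(1-\frac1{2p})a_s$. Together with \eqref{eq:holder} and $(1-\frac1{2p})^p\ge\frac12$, this proves \eqref{eq:mass}.

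For \eqref{eq:first-order}, let $\phi(\theta)=\Psi(X+\theta(Y-X))$, and let $\Delta$ be the left-hand side of \eqref{eq:first-order} minus $\Psi(X)$. Then $\phi'(0)=p\Delta$, and $\phi''\le2p^2n^2$ on $[0,1]$. By convexity, $\Pi$ is at most $\Pi(x)$ on the segment from $x$ to $\one_K$. Near-optimality therefore gives, for all $\theta\in[0,1]$,
\[ -\eta\le\phi(\theta)-\phi(0)\le\theta p\Delta+\theta^2p^2n^2. \]
Taking $\theta=\frac1{2p^2n^2}$ yields $\Delta\ge-1/p$.
\end{proof}

\section{The Rounding Algorithm and Proof of \Cref{thm:rounding}} \label{sec:rounding}

We use the parameters
\[
p=\left\lfloor\frac{\log n}{\log(2t)}\right\rfloor,\qquad
r=\left\lfloor\frac{2^{(1-\delta)p}}{64}\right\rfloor,\qquad
\beta=2^{\delta/3},\qquad
L=\left\lfloor\frac{6\log t}{\delta}\right\rfloor+1 .
\]
Note that $\max\{1,r\}\ge2^{(1-\delta)p}/128\ge\frac1{256}\,n^{(1-\delta)/\log(2t)}$. If $r=0$, it suffices to output one edge (or one vertex, for cliques). We may therefore assume $r\ge1$, which implies $p\ge2$. Our goal is a solution of size $r$. \Cref{fig:rounding} describes one run of the algorithm.

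\begin{figure}[htbp]
\begin{framed}
For $s=1,2$, let $\mu_s$ be uniform on $W_s$ and let $a_s=n^{1/p}/t$. Repeat the following for $L$ rounds.
\begin{enumerate}
\item \textbf{Relaxation:} Compute $(x,X)$ by \Cref{lem:solve}, using the current $\mu_1,\mu_2,a_1,a_2$.
\item \textbf{Extraction:} If $x$ satisfies \eqref{eq:extract}, output the solution from \Cref{lem:extraction} and stop.
\item \textbf{Pair Distribution:} Pick $s\in\{1,2\}$ uniformly at random, and abort if $F_s(X)=0$. Let $P_s$ be the distribution on $W_s\times W_s$ given by $P_s(u,v)=X_{uv}^p/F_s(X)$. Let $\nu(u)=\sum_vP_s(u,v)$ be its marginal, and let $\nu_u(v)=P_s(u,v)/\nu(u)$ whenever $\nu(u)>0$.
\item \textbf{New Guess:} With probability $\frac12$, set $\mu_s\leftarrow\nu$. Otherwise, sample $u\sim\nu$ and set $\mu_s\leftarrow\nu_u$. In both cases, set $a_s\leftarrow\beta a_s$.
\end{enumerate}
\end{framed}
\caption{Rounding Algorithm for MBB and Maximum Clique} \label{fig:rounding}
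\end{figure}

Since $(2t)^p\le n$, we have $a_s^p\ge n/t^p\ge2^p$ throughout the run. In particular, $a_s\ge1$ as required.

For the analysis, fix a clique $K$ of $H$ with $|K_1|,|K_2|\ge n/t$. For a distribution $\mu$ on $W_s$, define
\[ \Phi_s(\mu)=\sum_{v\in K_s}\mu(v)^{1-1/p}. \]
By \eqref{eq:holder}, we always have $\Phi_s(\mu)\le n^{1/p}$. We call the state of the algorithm \emph{valid} if $\Phi_s(\mu_s)\ge a_s$ for $s=1,2$, that is, if $\one_K$ satisfies \eqref{eq:guess}.

\begin{lemma}[One Round] \label{lem:round}
If a round starts in a valid state and does not stop in Step 2, then it ends in a valid state with probability at least $\rho:=\delta^2/(100\,t^4)$.
\end{lemma}

\begin{proof}
Since the state is valid, \eqref{eq:mass} and \eqref{eq:first-order} hold. Below, $a_1,a_2$ denote the values at the start of the round. Let $\psi_s=F_s(X)/a_s^{2p}$, so that $\Psi:=\Psi(X)=\psi_1+\psi_2$. We have $F_s(X)\ge f_s(x)>0$ by \eqref{eq:diag} and \eqref{eq:mass}, so both $P_1$ and $P_2$ are defined.
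\begin{itemize}
\item \textbf{Lower Bounding $\Psi$:} By \eqref{eq:mass}, $f_s(x)\ge2^{p-1}\ge2r$. So it is the second condition of \eqref{eq:extract} that fails, and $Q(x)>\frac{f_1(x)f_2(x)}{4r}\ge\frac{(a_1a_2)^p}{16r}$. The AM--GM inequality and \Cref{lem:moment} give
\begin{equation} \label{eq:psi-large}
\Psi\ge\frac{2\sqrt{F_1(X)F_2(X)}}{(a_1a_2)^p}\ge\frac{2^p\,Q(x)}{(a_1a_2)^p}>\frac{2^p}{16r}\ge4\cdot2^{\delta p}.
\end{equation}

\item \textbf{Finding a Good Side:} Let $g_s=a_s^{-2}\sum_{u,v\in K_s}P_s(u,v)^{1-1/p}$. The left-hand side of \eqref{eq:first-order} equals $\sum_sg_s\psi_s^{1-1/p}$. Since $\Psi\ge2$, its right-hand side is at least $(1-\frac1{2p})\Psi\ge2^{-1/p}\Psi$. By concavity of $z\mapsto z^{1-1/p}$,
\[ 2^{-1/p}\,\Psi\le g_1\psi_1^{1-1/p}+g_2\psi_2^{1-1/p}\le\max\{g_1,g_2\}\cdot2^{1/p}\,\Psi^{1-1/p}. \]
Hence some $s$ has $g_s\ge(\Psi/4)^{1/p}$, which is at least $2^\delta=\beta^3$ by \eqref{eq:psi-large}. Step 3 picks this $s$ with probability $\frac12$, and we assume that it does. Substituting $P_s(u,v)=\nu(u)\nu_u(v)$ and omitting vertices with $\nu(u)=0$, we get
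\begin{equation} \label{eq:chain}
\sum_{u\in K_s}\nu(u)^{1-1/p}\,\Phi_s(\nu_u)\ge\beta^3a_s^2 .
\end{equation}

\item \textbf{Finding a Good Guess:} If $\Phi_s(\nu)\ge\beta a_s$, then the first option in Step 4 gives a valid state, and we are done because $\frac14\ge\rho$. Suppose instead that $\Phi_s(\nu)<\beta a_s$, and let $R=\{u\in K_s:\Phi_s(\nu_u)\ge\beta a_s\}$. The vertices outside $R$ contribute at most $\beta a_s\Phi_s(\nu)\le\beta^2a_s^2$ to \eqref{eq:chain}. Therefore,
\[
(\beta-1)\,\frac{n^{2/p}}{t^2}\le(\beta^3-\beta^2)\,a_s^2\le\sum_{u\in R}\nu(u)^{1-1/p}\,\Phi_s(\nu_u)\overset{\eqref{eq:holder}}{\le}n^{2/p}\,\nu(R)^{1-1/p}.
\]
As $p\ge2$ and $\beta-1\ge\delta/5$, it follows that $\nu(R)\ge\delta^2/(25t^4)$. The second option in Step 4 gives a valid state whenever $u\in R$. Including the choices of side and option, this has probability at least $\nu(R)/4\ge\rho$. \qedhere
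\end{itemize}
\end{proof}

\begin{proof}[Proof of \Cref{thm:rounding}]
The initial state is valid, since $\Phi_s(\mu_s)=|K_s|\cdot n^{-1+1/p}\ge n^{1/p}/t$. By \Cref{lem:round}, with probability at least $\rho^L$, the run either stops in Step 2 or completes all $L$ rounds and ends in a valid state. The latter is impossible: after $L$ rounds we have $a_1a_2=\beta^Ln^{2/p}/t^2>n^{2/p}$, whereas a valid state has $a_s\le\Phi_s(\mu_s)\le n^{1/p}$.

Thus one run outputs a solution of size at least $r$ with probability at least $\rho^L=t^{-O(\log t)}$. Performing $\lceil n\rho^{-L}\rceil$ independent runs reduces the failure probability to $e^{-n}$. For the deterministic version, we try all of the at most $2(n+1)$ outcomes of Steps 3 and 4 in every round, which takes time $n^{O(L)}=n^{O(\log t)}$.
\end{proof}

\section{Putting Things Together: Proof of \Cref{thm:main}}

It remains to try all relevant values of $t$ and to compare the output with the optimum.

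\begin{proof}[Proof of \Cref{thm:main}]
We may assume $\eps<1$. Let $\delta=\eps/2$ and $\lambda=\sqrt{\log n}$. For MBB, we run the algorithm of \Cref{thm:rounding} with $t=2^i$ for each $i=1,\dots,\lceil2\lambda\rceil$. We return the largest biclique found, or a single edge if none is found. (If $G$ has no edge, there is nothing to do.) The running time is $2^{O(\lambda^2)}\cdot\poly(n)=\poly(n)$.

If $\OPT\le n/2^{2\lambda}$, a single edge achieves the claimed ratio. Otherwise, let $i\ge1$ be the smallest integer with $\OPT\ge n/2^i$. Then $i\le\lceil2\lambda\rceil$ and $\OPT\le4n/2^{i+1}$. With high probability, the ratio is at most
\begin{equation} \label{eq:ratio}
\frac{1024\,n}{2^{(i+1)+(1-\delta)\lambda^2/(i+1)}}\le\frac{1024\,n}{2^{2\sqrt{1-\delta}\cdot\lambda}}\le\frac{1024\,n}{2^{(2-\eps)\lambda}},
\end{equation}
where the first step is the AM--GM inequality. The proof for Maximum Clique is identical.

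For Chromatic Number, we try the same values $t=2^i$. For each, we repeatedly apply \Cref{thm:rounding} to the complement of the graph on the uncolored vertices, and give a new color to the independent set found (or to a single vertex if the call fails). Each call is amplified to failure probability $e^{-n}$, and we keep the best coloring. If the chromatic number $\chi$ is at least $2^{2\lambda}$, any coloring achieves the claimed ratio. Otherwise, take the smallest $i\ge1$ with $\chi\le2^i$, and let $c=\frac{1-\delta}{i+1}\le\frac12$. When $m$ vertices remain, they contain an independent set of size at least $m/2^i$, so we find one of size $\Omega(m^c)$. Halving $m$ thus takes $O(m^{1-c})$ colors, and we use $O(n^{1-c})$ colors in total. Since $\chi\ge2^{i-1}$, the ratio is bounded as in \eqref{eq:ratio}, up to a constant factor.
\end{proof}

With the deterministic version of \Cref{thm:rounding}, the same proof gives the same ratio in time $n^{O(\sqrt{\log n})}$. For deterministic polynomial time, let $t=2^{\lfloor(\log n)^{1/3}\rfloor}$ and $m=2^{\lfloor(\log n)^{2/3}\rfloor}$. Pad each side with fewer than $m$ isolated vertices and split it into blocks of size $m$. If $\OPT\ge n/t$, then some pair of blocks contains a balanced biclique of size at least $m/(2t)$. Trying all pairs takes time $n^2\cdot m^{O(\log t)}=\poly(n)$ and finds a balanced biclique of size $2^{\Omega((\log n)^{1/3})}$. This gives ratio $n/2^{\Omega((\log n)^{1/3})}$. For cliques, we use single blocks in place of pairs.

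\section{Barriers to Further Improvement} \label{sec:barriers}

\subsection{Sum-of-Squares: Proof of \Cref{thm:sos}}

Introduce a variable $z_u$ for each $u\in U\cup V$. A degree-$d$ \emph{pseudo-expectation of value $k$} is a linear functional $\pE$ on real polynomials of degree at most $d$ with three properties. First, $\pE[1]=1$. Second, $\pE[g^2]\ge0$ whenever $\deg g\le d/2$. Third, $\pE$ vanishes on all multiples, of degree at most $d$, of the polynomials
\[
z_u^2-z_u,\qquad z_uz_v\ \text{ for }(u,v)\in(U\times V)\setminus E,\qquad\sum_{u\in U}z_u-k,\qquad\sum_{v\in V}z_v-k .
\]
The integrality gap at degree $d$ is the largest possible ratio $k/\OPT$ with $k>0$. Here $\OPT\ge1$, because $\sum_{(u,v)\in E}\pE[z_uz_v]=k^2>0$. Degree $4$ already implies all constraints of the SDP in~\cite{Man26}.

For part (a), we combine the matchings of~\cite{CJO20} and the conditioning of~\cite{Lovett26} with \Cref{lem:moment}.

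\begin{proof}[Proof of \Cref{thm:sos}(a)]
Let $n$ be large and $t=2^{\sqrt{\log n}}$. Since $k\le n$, it suffices to show that $k\ge n/t$ implies $\OPT\ge2^{\Omega(\sqrt{\log n})}$. Index the sides as $U=\{u_i\}$ and $V=\{v_i\}$ with $i\in\mathbb Z_n$. By averaging, there is a shift $c$ such that the monomials $y_i=z_{u_i}z_{v_{i+c}}$ satisfy $\sum_i\pE[y_i]\ge k^2/n\ge n/t^2$. Let $H$ be the graph on $W_1=W_2=\mathbb Z_n$ in which $i\ne j$ are adjacent if $\{u_i,u_j\}\times\{v_{i+c},v_{j+c}\}\subseteq E$. A clique of size $r\ge2$ in $H$ gives an $r$-biclique in $G$. If the degree is at least $8$, then $x_i=\pE[y_i]$ and $X_{ij}=\pE[y_iy_j]$ define a point of $\cT$.

Let $p=\lfloor\log n/\log(2t^2)\rfloor$, and write $f=f_1(x)$ and $F=F_1(X)$. By convexity, $f\ge n/t^{2p}\ge2^p$. Suppose that $F>2^{p/2}f^2$. Since $F=\sum_{i:x_i>0}x_i^p\sum_j(X_{ij}/x_i)^p$, some $i$ has $\sum_j(X_{ij}/x_i)^p>2^{p/2}f$. Replacing $\pE$ by $g\mapsto\pE[y_i^2g]/x_i$ lowers the degree by $4$ and multiplies $f$ by more than $2^{p/2}$. As $f\le n$, this can happen at most $4\log t$ times. Starting from degree $O(\log t)$, we thus reach a point with $F\le2^{p/2}f^2$. There, \Cref{lem:moment} gives $Q(x)\le2^{1-p/2}f^2$, and \Cref{lem:extraction} applies with $r=\lfloor2^{p/2}/8\rfloor=2^{\Omega(\sqrt{\log n})}$.
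\end{proof}

For part (b), we follow Tulsiani~\cite{Tul09} in using a random constraint satisfaction problem built from a linear code, with the pseudo-expectation of Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08}. The additional point is that soundness must exclude bicliques, whose sides need not be internally consistent.

\begin{proof}[Proof of \Cref{thm:sos}(b)]
Let $\ell$ be a large multiple of $16$, and set $q=\ell^3$, $N=\ell^{8\ell}$, $m=N^{\ell/16}$ and $h=\ell^\ell/2$. Let $D\subseteq\F_2^q$ be a maximal linear code with minimum distance at least $\ell$. By maximality, the balls of radius $\ell-1$ around its codewords cover $\F_2^q$, so $t:=|D^\perp|\le q^\ell$.

For each $i\in[m]$, choose $v_{i1},\dots,v_{iq}\in[N]$ and $b_i\in\F_2^q$ uniformly and independently. Each side of $G$ is a copy of $\{(i,\alpha):i\in[m],\ \alpha\in b_i+D^\perp\}$. We say that $(i,\alpha)$ \emph{assigns} the value $\alpha_j$ to the variable $v_{ij}$. A left vertex and a right vertex are adjacent unless one assigns $0$ and the other assigns $1$ to some variable. Thus $n=mt$ and $\log n=\Theta(\ell^2\log\ell)$, so that $\ell\log\ell=\Theta(\sqrt{\log n\log\log n})$ and $n2^{-q}\le\frac12$.

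We show that, with positive probability, $\OPT<3Nt$ and there is a pseudo-expectation of value $m$ and degree $\lfloor h/q\rfloor=2^{\Omega(\ell\log\ell)}$. The gap is then at least $n/(3Nt^2)=n/2^{O(\ell\log\ell)}$, as claimed.
\begin{itemize}
\item \textbf{No Large Biclique:} Fix lists $J(v)\subseteq\F_2$, for $v\in[N]$, of total size at most $N$. Call $i$ \emph{compatible} if some vertex $(i,\alpha)$ assigns only values from these lists. This has probability at most $t2^{-q}$, independently for each $i$. So the probability that at least $3N$ indices are compatible is at most $(mt2^{-q})^{3N}\le8^{-N}$. There are at most $4^N$ choices of $J$. Hence, with probability $1-o(1)$, each of them has fewer than $3N$ compatible indices.

Given a biclique with sides $A$ and $B$, let $J_A(v)$ and $J_B(v)$ be the sets of values that the two sides assign to $v$. If both are non-empty, they are the same singleton. Thus $|J_A(v)|+|J_B(v)|\le2$ for every $v$, and one of $J_A,J_B$ has total size at most $N$. The corresponding side has fewer than $3Nt$ vertices.

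\item \textbf{Expansion:} Fix $I\subseteq[m]$ of size $s$, where $1\le s\le2h$, and reveal the $qs$ variables $v_{ij}$ with $i\in I$ in order. The probability that at least $\ell s/4$ of them repeat an earlier one is at most $(q^2s^2/N)^{\ell s/4}\le N^{-\ell s/8}=m^{-2s}$. With probability $1-o(1)$, this happens for no such $I$. In that case, for each $I$, at most $\ell s/2$ of the $qs$ positions share their variable with another of these positions.

For $c=(c_1,\dots,c_m)\in D^m$, let $|c|$ be the number of non-zero $c_i$. Let $\partial c=\sum_{i,j}c_{ij}e_{v_{ij}}\in\F_2^N$, where $e_v$ is a standard basis vector, and let $\sigma(c)=(-1)^{\sum_i\langle c_i,b_i\rangle}$. Every non-zero $c_i$ has Hamming weight $\wt(c_i)\ge\ell$, so
\begin{equation} \label{eq:expansion}
\wt(\partial c)\ge\ell|c|/2\ge|c|\qquad\text{whenever }|c|\le2h .
\end{equation}

\item \textbf{Pseudo-Expectation:} Call $S\in\F_2^N$ \emph{derivable} if $\wt(S)\le h$ and $S=\partial c$ for some $c$ with $|c|\le h$. By \eqref{eq:expansion}, this $c$ is unique. Let $\chi_S(\xi)=(-1)^{\langle S,\xi\rangle}$. Define a linear functional $\cL$ on functions $\F_2^N\to\R$ of Fourier degree at most $h$ by $\cL(\chi_S)=\sigma(c)$ if $S$ is derivable, and $\cL(\chi_S)=0$ otherwise. By \eqref{eq:expansion} again, if $S$ and $S'$ are derivable from $c$ and $c'$ and $\wt(S+S')\le h$, then $S+S'$ is derivable from $c+c'$. Consequently,
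\begin{equation} \label{eq:mult}
\cL(\chi_{S+S'})=\cL(\chi_S)\,\cL(\chi_{S'})\qquad\text{if $S$ is derivable and }\wt(S'),\,\wt(S+S')\le h .
\end{equation}
On vectors of weight at most $h/2$, the relation ``$S+S'$ is derivable'' is thus an equivalence. The matrix $(\cL(\chi_{S+S'}))_{S,S'}$ vanishes between different classes. Within the class of $S_0$, its entries are $\cL(\chi_{S+S_0})\cL(\chi_{S'+S_0})$. It is therefore positive semidefinite.

To define $\pE$, we substitute for $z_{(i,\alpha)}$, on both sides, the indicator of the event that $\xi_{v_{ij}}=\alpha_j$ for all $j$, and then apply $\cL$. These indicators have Fourier degree at most $q$, so $\pE$ is defined and non-negative on squares up to degree $\lfloor h/q\rfloor$. The Boolean and non-edge constraints hold pointwise. Finally, $\sum_\alpha z_{(i,\alpha)}$ becomes the average of $\sigma(c)\chi_{\partial c}$ over the $c$ supported on the index $i$. By \eqref{eq:mult}, multiplying a function of Fourier degree at most $h-q$ by this average does not change its value under $\cL$. Summing over $i$ gives the two size constraints with $k=m$. \qedhere
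\end{itemize}
\end{proof}

\subsection{Consequences of a Larger Constant}

The next statement is an application of the randomized graph products of Berman and Schnitger~\cite{BS92}. Their connection to coloring and to the threshold $2^{\sqrt{\log n}}$ goes back to Blum~\cite{Blum91} and Feige~\cite{Feige97}. We include the calculation to make the constant explicit.

\begin{proposition} \label{prop:product}
Let $C>0$ and $\frac{4\log3}{C^2}<\gamma<1$ be constants. If MBB has a randomized polynomial-time $O(n/2^{C\sqrt{\log n}})$-approximation, then in randomized time $N^{O(\log N)}$ we can find a balanced biclique of size $\Omega(N^{1-\gamma})$ in any $N\times N$ bipartite graph that has one of size at least $N/3$. If Maximum Clique has such an approximation, then $3$-colorable $N$-vertex graphs can be colored with $O(N^\gamma)$ colors in the same time.
\end{proposition}

\begin{proof}
Let $N$ be large, $\ell=\lceil\log N/\log3\rceil$ and $n=\lfloor N^{\gamma\ell}/2\rfloor$. On each side, sample $n$ independent uniform $\ell$-tuples of vertices. Join a left tuple to a right tuple if all edges between their entries are present. With high probability, the new graph has a balanced biclique of size at least $n/(2\cdot3^\ell)\ge n/(6N)$. The assumed algorithm then finds one of size $\Omega(2^{C\sqrt{\log n}}/N)$. This exceeds $2N$, because $C\sqrt{\log n}\ge(C\sqrt{\gamma/\log3}-o(1))\log N$ and $C\sqrt{\gamma/\log3}>2$.

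A fixed set of at most $N^{1-\gamma}$ vertices on one side contains $2N$ of the tuples with probability at most $(nN^{-\gamma\ell})^{2N}\le4^{-N}$. By a union bound, with high probability no such set does. The entries of the tuples found therefore form a biclique with more than $N^{1-\gamma}$ vertices on each side.

For coloring, we sample one family of tuples and join two tuples if their entries together form an independent set. The same calculation finds an independent set of size at least $N^{1-\gamma}$. Removing such sets repeatedly, until at most $N^\gamma$ vertices remain, uses $O(N^\gamma)$ colors in total.
\end{proof}

For example, replacing $2-\eps$ by $7$ in \Cref{thm:main} for Maximum Clique would give a quasi-polynomial-time $O(N^{0.13})$-coloring of $3$-colorable graphs. The best polynomial-time bound that we know of is $O(N^{0.1537})$~\cite{DKYY26}.

\section{Conclusion and Open Questions}

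We have shown that MBB and Maximum Clique can be approximated to within $n/2^{\Omega(\sqrt{\log n})}$ in randomized polynomial time, by repeatedly minimizing an $\ell_p$ objective over the basic SDP. For sum-of-squares, an $O(\sqrt{\log\log n})$ factor in the exponent remains between the upper and lower bounds. For general algorithms, it would be interesting to bring the hardness result of~\cite{KP06} down from $(\log n)^{3/4+\eps}$ to $(\log n)^{1/2+\eps}$, and to prove an analogue for MBB.

Our algorithm uses randomness only to select the next guess. Can this be done deterministically with $\poly(t)$ candidates per round? That would derandomize \Cref{thm:main}. Finally, the question of~\cite{Man26} about Maximum Edge Biclique remains open. Progress there requires a biclique with many more than $n$ edges, while the bicliques guaranteed by \Cref{thm:rounding} have fewer than $n$.

\end{document}
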